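\documentclass[a4paper,11pt]{article}

\usepackage[top=3.2cm, bottom=3cm, left=3.45cm, right=3.45cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[english]{babel}
\usepackage{tikz}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\sgn}{\mathrm{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}

\title{Fishburn numbers and the growth of\\ Vassiliev invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  The Fishburn numbers, which grow like $n!$ up to an exponential factor,
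  bound the number of independent Vassiliev knot invariants of order $n$.
  We show that this number is in fact at most $(\log n)^{19n}$ for large
  $n$, and hence is $n^{o(n)}$. The proof takes a Jacobi diagram apart,
  one or two legs at a time, until the exposed legs are antisymmetric.
  With the same procedure we prove that every connected Jacobi diagram
  with three legs is antisymmetric, and we prove Vogel's conjecture that
  the algebra $\Lambda$ of these diagrams is generated by
  $t,x_3,x_5,\dots$. It follows that the connected trivalent graphs with
  $2n$ vertices span a space of dimension $O(n^2)$ modulo the AS and IHX
  relations.
\end{abstract}

\section{Introduction}

Write $\xi_n$ for the $n$-th Fishburn number, so that
$$
  \sum_{n\geq 0}\xi_nx^n
  =\sum_{n\geq 0}\prod_{k=1}^n\bigl(1-(1-x)^k\bigr)
  =1+x+2x^2+5x^3+15x^4+\cdots.
$$
These numbers count interval orders and ascent sequences~\cite{BMCDK},
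certain triangular matrices~\cite{DP}, and the Fishburn trees of Cerbai
and Claesson~\cite{CC}. The series itself came from knot theory. Let
$\V_n$ be the space of rational Vassiliev invariants of knots of order at
most $n$. Chmutov and Duzhin~\cite{CD} and Ng~\cite{Ng} gave factorial
upper bounds for $\dim\V_n/\V_{n-1}$. Stoimenow~\cite{St} bounded it by
the number of matchings of a special kind, and Bollob\'as and
Riordan~\cite{BR} sharpened his estimate of that number. Zagier~\cite{Za}
then found the generating function above, which gives
$$
  \dim\V_n/\V_{n-1}\,\le\,\xi_n\,\sim\,
  \frac{12\sqrt{3}\,e^{\pi^2/12}}{\pi^{5/2}}\,
  n!\sqrt{n}\,\Bigl(\frac{6}{\pi^2}\Bigr)^{\!n}.
$$
This is the best published upper bound that we know of. In the other
direction, Dasbach~\cite{Da} produced $e^{c\sqrt{n}}$ independent
primitive invariants of order $n$.

The bijections just mentioned explain the number $\xi_n$ very well. They
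leave open how much it has to do with the dimension that it was introduced
to bound. That dimension is governed by Jacobi diagrams, which are graphs
with vertices of degree one and three, taken modulo two local relations.
We shall address two old problems about them.

\begin{itemize}
\item \emph{The growth problem}. Does $\dim\V_n$ grow like $n!$, or at
  least like a positive power of $n!$?
\item \emph{The generation problem}. The antisymmetric connected diagrams
  with three legs form a commutative algebra $\Lambda$, introduced by
  Vogel~\cite{Vo}, which acts on the other connected diagrams. Is
  $\Lambda$ generated by the triangle $t$ and the ladders
  $x_3,x_5,\dots$?
\end{itemize}

A positive answer to the second question is known as Vogel's conjecture;
see~\cite{CDM,Kn2,Vo}. It has been confirmed by computer up to degree
twelve~\cite{Kn1,Kn2,Wi}. It has also remained unknown whether a connected
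diagram with three legs can fail to be antisymmetric~\cite{KS}.

The answer to the first question is no. Theorem~\ref{thm_growth} states
that
$$
  \dim\V_n\le(\log n)^{19n}
$$
for all sufficiently large $n$. Thus $\dim\V_n=\xi_n^{\,o(1)}$. The answer
to the second question is yes, by Theorem~\ref{thm_vogel}, and every
connected diagram with three legs is antisymmetric, by
Theorem~\ref{thm_three}. Both answers come from one elementary procedure.
It borrows two ideas from the theory of Lie algebras, Kostrikin's sandwich
elements~\cite{Ko} and the Weisfeiler filtration~\cite{We}, and applies
them to an arbitrary linear functional on diagrams.

In Section~\ref{sec_diagrams} we recall Jacobi diagrams and weight
systems. We define three moves, the \emph{bracket}, the \emph{chord} and
the \emph{cut}, each of which removes a small piece of a diagram.

In Section~\ref{sec_separated} we study \emph{separated} legs, which a
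weight system does not allow to come close to each other. The key result,
Proposition~\ref{prop_sweep}, trades a separated set that is not
antisymmetric for a larger separated set on a diagram with fewer loops.

In Section~\ref{sec_trees} we deduce that diagrams can be split either
along few edges or along many antisymmetrized edges. Repeated splitting is
recorded by a binary tree, and counting these trees solves the growth
problem.

In Section~\ref{sec_vogel} we solve the generation problem, and we derive
a subexponential bound for the finite type invariants of homology spheres.

In Section~\ref{sec_final} we compare the upper and lower bounds for
$\dim\V_n$ and list some open problems.

\section{Jacobi diagrams and weight systems}\label{sec_diagrams}

All vector spaces are over $\Q$, logarithms are natural, and
$[n]=\{1,\dots,n\}$. A \emph{Jacobi diagram}, or just a \emph{diagram}, is
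a finite graph whose vertices have degree one or three, with a cyclic
order of the half-edges at each trivalent vertex. Multiple edges and
self-loops are allowed. The vertices of degree one are the \emph{legs},
and a leg is \emph{carried} by its neighbor. The \emph{number of loops} of
a connected diagram is its first Betti number.

For a finite set $S$, let $\J_r(S)$ be the space spanned by the connected
diagrams with $r$ loops whose legs are labeled bijectively by $S$, modulo
two relations. The AS relation says that reversing the cyclic order at a
vertex changes the sign. The IHX relation is
\begin{equation}\label{eq_ihx}
  H(ab|cd)+H(ac|db)+H(ad|bc)=0.
\end{equation}
Here the three diagrams agree away from an edge $e$, and in $H(ab|cd)$ the
two ends of $e$ have cyclic orders $(a,b,e)$ and $(c,d,e)$.

We shall also use IHX in a second form. Given a directed edge $e$ of a
diagram $G$, let $G[u,e]$ be obtained by subdividing $e$ with a vertex that
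carries a new leg $u$, in the cyclic order (incoming, $u$, outgoing).
Reversing $e$ changes the sign. If $e_1,e_2,e_3$ are the edges directed
away from a trivalent vertex, then IHX reads $\sum_i G[u,e_i]=0$. Summing
over a set $U$ of trivalent vertices gives
\begin{equation}\label{eq_kirchhoff}
  \sum_{e\text{ leaving }U}G[u,e]=0.
\end{equation}
The same identity holds if the new edge leads to another part of the
diagram instead of a leg.

A \emph{weight system} is a linear functional $W$ on $\J_r(S)$. Its
\emph{support} is the set of diagrams $D$ with $W(D)\neq0$. Permutations
of $S$ act on diagrams and on weight systems. We say that $W$ is
\emph{antisymmetric in} $P\subseteq S$ if each transposition of $P$
negates it, and simply \emph{antisymmetric} if this holds for $P=S$. The
\emph{distance} between two legs is the least number of trivalent vertices
on a path joining them.

\begin{definition}
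  Let $W$ be a weight system on $\J_r(S)$. A leg $u$ is \emph{central} if
  no diagram in the support has $u$ at distance one from another leg. A
  set $P\subseteq S$ is \emph{separated} if its legs are central and no
  diagram in the support has two legs of $P$ at distance two.
\end{definition}

The following facts about central legs are standard; compare the commuting
legs of Kuperberg~\cite{Ku}.

\begin{lemma}\label{lem_central}
  Let $W$ be a nonzero weight system on $\J_r(S)$, with $r\ge1$.
  \begin{enumerate}
  \item If $u$ is central, then in every diagram of the support the vertex
    carrying $u$ lies on a cycle.
  \item If $r=1$, then a separated set has at most one element.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Suppose that the vertex carrying $u$ in $D$ lies on no cycle. Then
  $D=\pm G[u,e]$, where $e$ is a bridge of $G$. If $e$ ends in a leg, then
  $u$ is at distance one from that leg. Otherwise we apply
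  \eqref{eq_kirchhoff} to the trivalent vertices on one side of $e$, and
  write $D$ as a combination of diagrams in which $u$ is at distance one
  from another leg. In both cases $W(D)=0$.

  Now let $r=1$, let $u$ and $v$ be central, and let $W(D)\neq0$. Both
  legs are carried by the unique cycle of $D$. By \eqref{eq_kirchhoff},
  moving $u$ past a vertex of the cycle changes $D$ by a diagram in which
  $u$ is attached to a bridge, and $W$ vanishes on that diagram. Hence we
  can move $u$ to distance two from $v$ without leaving the support.
\end{proof}

\begin{figure}
\begin{center}
\begin{tikzpicture}[scale=.6, semithick]
  \begin{scope}
    \draw[fill=gray!15] (0,0) rectangle (3.4,1);
    \node at (1.7,.5){$B$};
    \draw (1.7,1)--(1.7,2);
    \node[right] at (1.7,1.45){$p$};
    \draw (1.7,2)--(1,3) node[above]{$u$};
    \draw (1.7,2)--(2.4,3) node[above]{$v$};
    \fill (1.7,2) circle (3pt);
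    \node at (1.7,-.7){bracket};
  \end{scope}
  \begin{scope}[xshift=6cm]
    \draw[fill=gray!15] (0,0) rectangle (3.4,1);
    \node at (1.7,.5){$B$};
    \draw (1,1)--(1,3) node[above]{$u$};
    \draw (2.4,1)--(2.4,3) node[above]{$v$};
    \draw (1,2)--(2.4,2);
    \node[left] at (1,1.45){$p$};
    \node[right] at (2.4,1.45){$q$};
    \fill (1,2) circle (3pt) (2.4,2) circle (3pt);
    \node at (1.7,-.7){chord};
  \end{scope}
  \begin{scope}[xshift=12cm]
    \draw[fill=gray!15] (0,0) rectangle (3.4,1);
    \node at (1.7,.5){$B$};
    \draw (1,1)--(1.7,2)--(2.4,1);
    \draw (1.7,2)--(1.7,3) node[above]{$u$};
    \node[left] at (1.25,1.5){$p$};
    \node[right] at (2.15,1.5){$q$};
    \fill (1.7,2) circle (3pt);
    \node at (1.7,-.7){cut};
  \end{scope}
\end{tikzpicture}
\end{center}
\caption{The three moves. The value of the new weight system on $B$ is the
value of the old one on the whole picture. The remaining legs of $B$ are
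not drawn.}\label{fig_moves}
\end{figure}

Next we define three \emph{moves}, illustrated in Figure~\ref{fig_moves}.
Each turns a weight system $W$ on $\J_r(S)$ into a weight system $W'$ by
the rule $W'(B)=W(D)$, where $D$ is built from $B$ as follows.

\begin{itemize}
\item The \emph{bracket} of $u$ and $v$ replaces these two labels with one
  new label $p$, and keeps the number of loops. To obtain $D$, turn the leg
  $p$ of $B$ into a trivalent vertex carrying $u$ and $v$.
\item The \emph{chord} on $u$ and $v$ replaces them with two new labels
  $p$ and $q$, and lowers the number of loops by one. To obtain $D$, turn
  $p$ and $q$ into adjacent trivalent vertices carrying $u$ and $v$,
  respectively.
\item The \emph{cut} at $u$ replaces it with two new labels $p$ and $q$,
  and lowers the number of loops by one. To obtain $D$, merge $p$ and $q$
  into one trivalent vertex carrying $u$.
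\end{itemize}
The cyclic orders at the new vertices are fixed once and for all. They
only affect the sign of $W'$.

\begin{lemma}\label{lem_moves}
  Let $W$ be a nonzero weight system on $\J_r(S)$. Assume that $r\ge2$, or
  that $r=1$ and $|S|\ge3$.
  \begin{enumerate}
  \item If $u$ is central, then the cut at $u$ is nonzero.
  \item If $u$ and $v$ are central and $\{u,v\}$ is not separated, then
    the chord on $u$ and $v$ is nonzero and is symmetric in $p$ and $q$.
  \end{enumerate}
  For any $r\ge1$, if $u$ is not central, then its bracket with some other
  leg is nonzero.
\end{lemma}
\begin{proof}
  The last claim restates the definition of a central leg. For the others,
  take $D$ in the support, with $u$ and $v$ at distance two in the second
  case. By Lemma~\ref{lem_central}, the one or two vertices that carry
  these legs lie on a cycle, consecutively in the second case. The cycle
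  has a further vertex, since otherwise $r=1$ and $|S|\le2$. Removing the
  carrying vertices therefore leaves a connected diagram $B$ with $r-1$
  loops, and $W'(B)=\pm W(D)\neq0$.

  In the case of a chord, $D$ is obtained by attaching $u$ and then $v$
  along a directed edge. Exchanging $p$ and $q$ reverses that edge. This
  produces two sign changes, which cancel, and it reverses the order of
  $u$ and $v$. By IHX, the two orders differ by a diagram in which $u$ and
  $v$ are at distance one, and $W$ vanishes there.
\end{proof}

A \emph{pool} is a distinguished nonempty set $P$ of legs. A \emph{pool
move} is a bracket involving at least one leg of $P$, or a chord or cut
involving only legs of $P$. Its new legs are put in the pool. A
\emph{symmetrization} replaces $W$ with $W+(x\,y)W$, where $x,y\in P$. A
\emph{descendant} of $(W,P)$ is a pair $(W',P')$ obtained by finitely many
pool moves and symmetrizations.

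\section{Separated legs}\label{sec_separated}

We wish to show that a large separated set cannot be destroyed by moves,
provided that the moves are chosen with care. To keep track of it, we
measure how far each leg must stay from one fixed leg.

\begin{definition}
  Let $W$ be a weight system and let $x$ be a leg, called the
  \emph{reference}. For $i\ge0$, a leg $u\neq x$ has \emph{depth at least
  $i$} if, in every diagram of the support, the distance between $x$ and
  $u$ is greater than $i+1$.
\end{definition}

Thus $x$ is central if and only if all other legs have depth at least $0$.
In a separated set containing $x$, the other legs have depth at least $1$.

\begin{lemma}\label{lem_tripod}
  Let $u$ and $v$ have depths at least $i$ and $j$. Suppose that a diagram
  $D$ contains a subtree whose leaves are $x$, $u$ and $v$, and which has
  at most $i+j+2$ other vertices. Then $W(D)=0$.
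\end{lemma}
\begin{proof}
  The subtree consists of three branches that meet at a vertex $w$. We use
  induction on the length of the branch from $w$ to $x$. If this branch
  has an interior vertex, apply \eqref{eq_ihx} to its edge at $w$. In the
  two new diagrams, that interior vertex has been moved to the branch of
  $u$ or to the branch of $v$. The subtree has the same size as before and
  the branch of $x$ is shorter, so $W$ vanishes on both.

  Now suppose that $w$ carries $x$. Let $\alpha$ and $\beta$ be the numbers
  of interior vertices on the branches of $u$ and $v$. Since
  $\alpha+\beta\le i+j+1$, we have $\alpha\le i$ or $\beta\le j$. In the
  first case $u$ is at distance at most $i+1$ from $x$, and in the second
  $v$ is at distance at most $j+1$ from $x$. Either way $W(D)=0$.
\end{proof}

\begin{lemma}\label{lem_depth}
  Let $u$ and $v$ have depths at least $i$ and $j$, respectively.
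  \begin{enumerate}
  \item After the bracket of $u$ and $v$, the new leg has depth at least
    $i+j$.
  \item After the chord on $u$ and $v$, both new legs have depth at least
    $i+j-1$, provided that $i+j\ge1$.
  \item After the cut at $u$, both new legs have depth at least $i-1$,
    provided that $i\ge1$.
  \end{enumerate}
  In each case, a lower bound on the depth of any other leg remains valid.
\end{lemma}
\begin{proof}
  Let $B$ and $D$ be as in the definition of the move. Take a path in $B$
  from $x$ to a new leg, with $d$ trivalent vertices. For a bracket, it
  extends in $D$ to a subtree with leaves $x,u,v$ and $d+1$ other vertices.
  For a chord, it extends to such a subtree with $d+2$ other vertices. By
  Lemma~\ref{lem_tripod}, we have $W(D)=0$ if $d\le i+j+1$ in the first
  case, and if $d\le i+j$ in the second. For a cut, the path extends to a
  path from $x$ to $u$ with $d+1$ trivalent vertices, so $W(D)=0$ if
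  $d\le i$. Finally, a path in $B$ between two legs that the move does not
  touch is also a path in $D$.
\end{proof}

The next lemma shows that symmetry gains one unit of depth.

\begin{lemma}\label{lem_sandwich}
  Suppose that $\{x,y\}$ is separated and that $W$ is symmetric in $x$ and
  $y$. Then $y$ has depth at least $2$ with respect to $x$.
\end{lemma}
\begin{proof}
  A diagram with $x$ and $y$ at distance three is obtained, up to sign,
  from a diagram $G$ by attaching $x$ and $y$ to two different half-edges
  at a trivalent vertex $w$. Direct the three half-edges at $w$ away from
  $w$. Let $f_{ij}$ be the value of $W$ when $y$ is attached to the $j$-th
  half-edge and then $x$ is attached to the $i$-th, next to $w$. We have
  $f_{ii}=0$ by separation, $f_{ij}=f_{ji}$ by symmetry, and
  $\sum_if_{ij}=0$ by \eqref{eq_kirchhoff}. That is,
  $$
    f_{12}+f_{13}=f_{12}+f_{23}=f_{13}+f_{23}=0,
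  $$
  and so all the $f_{ij}$ vanish.
\end{proof}

\begin{remark}
  One may think of legs as elements of a Lie algebra with an invariant
  form. A separated symmetric pair then corresponds to an element $x$ with
  $(\mathrm{ad}\,x)^2=0$, and Lemma~\ref{lem_sandwich} to the identity
  $\mathrm{ad}\,x\,\mathrm{ad}\,a\,\mathrm{ad}\,x=0$ satisfied by
  sandwiches~\cite{Ko}. Depth corresponds to the Weisfeiler
  filtration~\cite{We} defined by the centralizer of $x$. We do not assume
  that $W$ comes from a Lie algebra.
\end{remark}

\begin{proposition}\label{prop_sweep}
  Let $W$ be a weight system on $\J_r(S)$, with $r\ge1$. Suppose that the
  pool $P$ is separated and that $W$ is not antisymmetric in $P$. Then
  $(W,P)$ has a descendant $(W',P')$, on diagrams with $r'$ loops, such
  that
  $$
    W'\neq0,\qquad P'\text{ is separated},\qquad |P'|>|P|
    \qquad\text{and}\qquad 1\le r'<r.
  $$
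  If $P=S$, we may also require the last step to be a chord or a cut,
  applied to central legs of a weight system with at least two loops.
\end{proposition}
\begin{proof}
  There are $x,y\in P$ with $W+(x\,y)W\neq0$, and we first replace $W$ with
  this symmetrization. The set $P$ is still separated. Take $x$ as the
  reference and give each other leg a \emph{mark}: $2$ for $y$, $1$ for the
  remaining legs of the pool, and $0$ for the legs outside the pool. By
  Lemma~\ref{lem_sandwich}, the mark of each leg is a lower bound for its
  depth. The marks add up to $|P|$.

  Call the legs of the pool other than $x$ \emph{active}. As long as
  possible, perform the first of the following steps that applies.
  \begin{enumerate}
  \item If an active leg is not central, take a nonzero bracket of it with
    another leg. If their marks are $i$ and $j$, mark the new leg $i+j$.
  \item If two active legs, with marks $i$ and $j$, do not form a separated
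    set, take the chord on them. Mark both new legs $i+j-1$.
  \item If an active leg has mark $i\ge2$, take the cut at it. Mark both
    new legs $i-1$.
  \end{enumerate}

  We claim that, throughout, the weight system is nonzero and has at least
  one loop, the marks are lower bounds for the depths, and there are active
  legs, all with positive marks. Suppose that this holds at some moment.
  Then $x$ is central, so the first step never involves $x$. If the first
  step does not apply, then every leg of the pool is central, and $x$ forms
  a separated set with any active leg. By Lemma~\ref{lem_central} there are
  at least two loops. Hence, by Lemma~\ref{lem_moves}, whichever step is
  performed gives a nonzero weight system with at least one loop. The new
  marks are positive, and they are lower bounds for the depths by
  Lemma~\ref{lem_depth}. This proves the claim.

  The sum of the marks never decreases. Indeed, the first step preserves
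  it, while
  $$
    2(i+j-1)\ge i+j\quad\text{if }i,j\ge1,
    \qquad\text{and}\qquad
    2(i-1)\ge i\quad\text{if }i\ge2.
  $$
  The procedure terminates, because the first step lowers the number of
  legs and the other two lower the number of loops. At the end the pool
  $P'$ is separated and every active leg has mark $1$. Thus
  $|P'|-1\ge|P|$. Only a cut enlarges the pool, so $r'<r$.

  Finally, if $P=S$, then all marks are positive. A bracket then creates a
  mark of at least $2$, and so it is not the last step.
\end{proof}

\begin{corollary}\label{cor_antisym}
  Let $W$ be a nonzero weight system with at least one loop and with a
  separated pool $P$. Then $(W,P)$ has a descendant $(W',P')$ with at least
  one loop such that $W'$ is nonzero and antisymmetric in $P'$, and
  $|P'|\ge|P|$.
\end{corollary}
\begin{proof}
  Apply Proposition~\ref{prop_sweep} as many times as possible. The number
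  of loops drops each time.
\end{proof}

Corollary~\ref{cor_antisym} is all that we need for the growth problem.
When the pool contains every leg we can say more, since the last step of
Proposition~\ref{prop_sweep} is then unable to produce antisymmetry.

\begin{lemma}\label{lem_cut}
  Let $W$ be a nonzero weight system on $\J_r(S)$, with $r\ge1$ and
  $|S|\ge3$. If $u$ is central, then the cut $W'$ at $u$ is not
  antisymmetric.
\end{lemma}
\begin{proof}
  Suppose that it is. Extend $W$ and $W'$ by zero to disconnected diagrams;
  the extension of $W'$ is still antisymmetric. Write
  $S\setminus\{u\}=\{s_1,\dots,s_k\}$, where $k\ge2$. By
  Lemma~\ref{lem_moves}, there is a diagram $B$ with $W'(B)\neq0$. Delete
  from $B$ the leg $p$ and the vertex carrying it, and turn the two other
  half-edges at that vertex into legs. We obtain a diagram $K$, possibly
  disconnected, with $k+3$ legs. Forget their labels and number them
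  $1,\dots,k+3$.

  Let $\pi=(b,c,a,d_1,\dots,d_k)$ be a permutation of $[k+3]$. Form a
  diagram $K_\pi$ by merging $b$ and $c$ into a vertex that carries $p$, in
  the cyclic order $(p,b,c)$, and by labeling $a$ with $q$ and $d_i$ with
  $s_i$. Put
  $$
    \psi_{bc}=\sgn(\pi)\,W'(K_\pi).
  $$
  Since $W'$ is antisymmetric, this number depends only on $b$ and $c$. By
  AS we have $\psi_{bc}=\psi_{cb}$. One of these numbers is $\pm W'(B)$.

  Let $G$ be obtained from $K$ by merging $a,b,c$ into one trivalent
  vertex, in this cyclic order, and by labeling $d_i$ with $s_i$. Let $e_a$
  be the edge that leaves the new vertex through $a$. Up to a sign fixed by
  our convention for cuts,
  $$
    W'(K_\pi)=W\bigl(G[u,e_a]\bigr).
  $$
  If $K_\pi$ is connected, this is the definition of $W'$. Otherwise $G$ is
  disconnected or $e_a$ is a bridge, and both sides vanish by
  Lemma~\ref{lem_central}. Cyclic permutations of $a,b,c$ change neither
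  $G$ nor $\sgn(\pi)$, and so \eqref{eq_kirchhoff} gives
  $$
    \psi_{ab}+\psi_{bc}+\psi_{ca}=0
  $$
  for all distinct $a,b,c$. Adding the equations for $abc$ and $abd$, and
  subtracting those for $acd$ and $bcd$, we find that
  $\psi_{ab}=\psi_{cd}$ for disjoint pairs. Since $k+3\ge5$, the three
  pairs inside any triple are disjoint from a common pair. Their values are
  therefore equal, and hence zero. This contradicts $W'(B)\neq0$.
\end{proof}

\begin{theorem}\label{thm_separated}
  Let $r\ge1$ and $|S|\ge3$. If a weight system on $\J_r(S)$ vanishes
  whenever two legs are at distance at most two, then it is antisymmetric.
\end{theorem}
\begin{proof}
  Take a counterexample $W$ with $r$ minimal and apply
  Proposition~\ref{prop_sweep} with $P=S$. The resulting $W'$ is nonzero,
  has fewer loops and has at least four legs, which form a separated set.
  By minimality, $W'$ is antisymmetric. If the last step was a chord, then
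  $W'$ is symmetric in two legs by Lemma~\ref{lem_moves}. If it was a cut,
  then it was applied to a weight system with at least three legs, and
  Lemma~\ref{lem_cut} applies. Both cases are impossible.
\end{proof}

\begin{example}
  The assumption $|S|\ge3$ cannot be dropped. The Lie superalgebra
  $D(2,1;\alpha)$ gives nonzero symmetric weight systems on diagrams with
  two legs that vanish on every diagram with a double edge~\cite{Vo}. Their
  two legs are separated. For such a weight system, the procedure of
  Proposition~\ref{prop_sweep} performs a single cut and ends with three
  antisymmetric legs.
\end{example}

\section{Decomposition trees and Vassiliev invariants}\label{sec_trees}

Let $A$ and $B$ be connected diagrams with $a$ and $b$ loops, each having a
trivalent vertex. Suppose that they share a set $P$ of $m\ge1$ labels. We
write $A\circ B$ for the diagram obtained by gluing the legs with equal
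labels. It has
\begin{equation}\label{eq_loops}
  r=a+b+m-1
\end{equation}
loops. We also define
$$
  A\wedge B=\sum_{\sigma}\sgn(\sigma)\,A\circ\sigma B,
$$
where $\sigma$ runs over the permutations of $P$. Both operations respect
AS and IHX in each argument. There are $m!$ ways to glue two given sets of
$m$ legs with $\circ$, but only one, up to sign, with $\wedge$.

\begin{proposition}\label{prop_split}
  Let $r\ge2$, let $N\ge2$ and let $S$ be nonempty. Then $\J_r(S)$ is
  spanned by elements of the following two kinds:
  \begin{enumerate}
  \item $A\circ B$, with $m\le N$ and $a,b\le\lceil r/2\rceil$;
  \item $A\wedge B$, with $m\ge N$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  We show that a nonzero weight system $W$ is nonzero on one of these
  elements. Start with a pool consisting of a single leg. Every descendant
  $(W',P')$ has the form
  \begin{equation}\label{eq_descendant}
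    W'(B)=\sum_i c_i\,W(A_i\circ B),
  \end{equation}
  where the $A_i$ are connected diagrams, glued to $B$ along $P'$. Indeed,
  at the start we may take a single edge for $A_1$. A pool move adds the
  piece shown in Figure~\ref{fig_moves} to each $A_i$, attaching it along
  at least one leg, and a symmetrization only relabels and adds. After the
  first move, each $A_i$ has a trivalent vertex.

  While the current weight system has more than $\lfloor r/2\rfloor$ loops,
  proceed as follows. If a leg of the pool is not central, take a nonzero
  bracket of it with another leg. If all legs of the pool are central but
  the pool is not separated, take a nonzero chord. If the pool is separated
  and has fewer than $N$ legs, take the cut at one of them. These moves are
  available by Lemma~\ref{lem_moves}, and the pool never has more than $N$
  legs. The procedure ends in one of two ways.

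  Suppose that the number of loops reaches $b=\lfloor r/2\rfloor\ge1$.
  Choose $B$ with $W'(B)\neq0$. By \eqref{eq_descendant}, some
  $A_i\circ B$ is in the support of $W$, and by \eqref{eq_loops} it is of
  the first kind.

  Otherwise we reach a separated pool with exactly $N$ legs. By
  Corollary~\ref{cor_antisym}, there is a further descendant $(W',P')$,
  with $m=|P'|\ge N$, that is nonzero and antisymmetric in $P'$. If
  $W'(B)\neq0$, then
  $$
    \sum_ic_i\,W(A_i\wedge B)=m!\,W'(B)\neq0,
  $$
  and so $W$ is nonzero on an element of the second kind.
\end{proof}

We shall apply Proposition~\ref{prop_split} again to $A$ and $B$, and so
on, until no piece has more than one loop.

\begin{definition}
  A \emph{decomposition tree} is a binary tree in which every internal node
  has two children and is declared \emph{plain} or \emph{alternating},
  together with the following data:
  \begin{itemize}
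  \item for each leaf, a connected diagram with at least one trivalent
    vertex and at most one loop;
  \item an assignment of some legs of these diagrams to ancestors of their
    leaves, such that each internal node $\nu$ receives the same number
    $m_\nu\ge1$ of legs from its left and right subtrees;
  \item for each plain node, a bijection between these two sets of legs.
  \end{itemize}
  Its \emph{value} is obtained by gluing along the given bijection at each
  plain node, and by taking the signed sum over all bijections at each
  alternating node. The value is well defined up to sign, and its legs are
  the unassigned ones.
\end{definition}

Let $r_\nu$ be the number of loops of the diagrams assembled at the node
$\nu$. Fix a large integer $n$ and put $\varepsilon=(\log n)^{-2}$. We call
a decomposition tree \emph{balanced} if its diagrams have at most $2n$
trivalent vertices in total, if $r_\nu\le n$ at the root, and if every
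internal node $\nu$ has $r_\nu\ge2$ and satisfies the appropriate one of
the following conditions:
\begin{itemize}
\item $\nu$ is plain, $m_\nu\le\varepsilon r_\nu+2$, and both children have
  at most $2r_\nu/3$ loops;
\item $\nu$ is alternating and $m_\nu>\varepsilon r_\nu+1$.
\end{itemize}

\begin{lemma}\label{lem_count}
  There is a constant $C$ such that, for large $n$, there are at most
  $C^n(\log n)^{18n}$ balanced decomposition trees, if we disregard the
  cyclic orders and the labels of the unassigned legs.
\end{lemma}
\begin{proof}
  There are at most $2n$ leaves, so the binary tree and the types of its
  nodes can be chosen in $e^{O(n)}$ ways. A connected diagram with $v\ge1$
  trivalent vertices and at most one loop comes from a plane binary tree
  with $v$ internal vertices, rooted at a leg, by gluing at most one pair
  of its $v+2$ legs. There are at most $4^v(v+2)^2\le36^v$ such diagrams.
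  Hence the diagrams at the leaves can also be chosen in $e^{O(n)}$ ways.

  We may assume that $\varepsilon\le1/3$. Then both children of an internal
  node $\nu$ have at most $(1-\varepsilon)r_\nu$ loops; for an alternating
  node this follows from \eqref{eq_loops}. A leaf thus has at most
  $1+\varepsilon^{-1}\log n=1+(\log n)^3$ ancestors. The diagrams have at
  most $6n$ legs in total, and so the number of assignments is at most
  $$
    \bigl(2+(\log n)^3\bigr)^{6n}=e^{O(n)}(\log n)^{18n}.
  $$

  It remains to choose the bijections. A plain node with $j$ plain nodes
  strictly above it satisfies $2\le r_\nu\le(2/3)^jn$, so $j$ takes at most
  $3\log n$ values. Among the plain nodes with a given $j$, none is an
  ancestor of another, and by \eqref{eq_loops} their numbers of loops add
  up to at most $n$. Therefore
  $$
    \sum_{\nu\text{ plain}}r_\nu\le3n\log n.
  $$
  At a plain node, $m_\nu\le r_\nu+1\le n+1$ and
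  $m_\nu\le\varepsilon r_\nu+2$, which gives
  $m_\nu!\le2(n+1)^{\varepsilon r_\nu}$. The number of choices for all the
  bijections is thus at most
  \begin{equation*}
    2^{2n}(n+1)^{3\varepsilon n\log n}=e^{O(n)}.\qedhere
  \end{equation*}
\end{proof}

Let $p_n$ be the dimension of the space spanned by the connected diagrams
with $2n$ vertices and at least one leg, modulo AS and IHX, where now the
legs are unlabeled. We use the following standard fact~\cite{BN,CDM}: the
dimension of $\V_n/\V_{n-1}$ is at most that of the degree $n$ part of a
polynomial algebra with $p_j$ generators in each degree $j\ge1$.

\begin{theorem}\label{thm_growth}
  For all sufficiently large $n$,
  $$
    \dim\V_n\le(\log n)^{19n}.
  $$
\end{theorem}
\begin{proof}
  Let $n$ be large. A connected diagram with $2n$ vertices and at least one
  leg has at most $n$ loops. Label its legs, and expand it by
  Proposition~\ref{prop_split} with $N=\lfloor\varepsilon r\rfloor+2$,
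  where $r$ is its number of loops. In each term, expand in the same way
  every piece that has at least two loops, keeping $\varepsilon$ fixed.
  Each piece has legs, and it has fewer loops than its parent. As
  $\lceil r/2\rceil\le2r/3$ for $r\ge2$, we end up with a linear
  combination of values of balanced decomposition trees. By
  Lemma~\ref{lem_count},
  $$
    p_n\le C^n(\log n)^{18n}.
  $$
  Consequently there is a constant $C'$ such that $p_j\le K^j$ for all
  $j\le n$, where $K=C'(\log n)^{18}$. An integer $j\ge1$ has $2^{j-1}$
  compositions, and so the polynomial algebra above has dimension at most
  $(2K)^j$ in each degree $j\le n$. Summing over $j$ gives
  $\dim\V_n\le(4K)^n$, which is at most $(\log n)^{19n}$ for large $n$.
\end{proof}

\section{Vogel's algebra}\label{sec_vogel}

Let $\Lambda_r$ be the space of antisymmetric elements of $\J_r([3])$, and
let $\Lambda=\bigoplus_{r\ge0}\Lambda_r$. An element of $\Lambda$ can be
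inserted in place of a trivalent vertex of a connected diagram.
Vogel~\cite{Vo} showed that the result does not depend on the vertex. This
makes $\Lambda$ a graded commutative algebra, whose unit is the tree with
three legs, and it makes $\bigoplus_r\J_r(S)$ a $\Lambda$-module whenever
$|S|\ge3$. We write $\Lambda_+=\bigoplus_{r\ge1}\Lambda_r$.

The element $t\in\Lambda_1$ is the triangle with a leg at each corner. By
IHX, inserting a \emph{bubble}, that is, a double edge, into an edge of a
diagram multiplies it by $\pm2t$. The element $x_n\in\Lambda_n$ is obtained
from a ladder with $n$ rungs by merging the two ends of one rail into a
vertex that carries the third leg; see Figure~\ref{fig_generators}. The
signs of these elements will play no role.

\begin{figure}
\begin{center}
\begin{tikzpicture}[scale=.6, semithick]
  \node at (-2,.7){$t=$};
  \draw (0,0)--(2,0)--(1,1.5)--cycle;
  \draw (0,0)--(-.8,-.5) (2,0)--(2.8,-.5) (1,1.5)--(1,2.5);
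  \fill (0,0) circle (3pt) (2,0) circle (3pt) (1,1.5) circle (3pt);
  \begin{scope}[xshift=8cm]
    \node at (-1.8,.7){$x_5=$};
    \draw (-.3,-.4)--(6.3,-.4);
    \draw (1,.7)--(5,.7);
    \draw (1,.7) .. controls (-.2,.7) and (.2,1.7) .. (3,1.7);
    \draw (5,.7) .. controls (6.2,.7) and (5.8,1.7) .. (3,1.7);
    \draw (3,1.7)--(3,2.5);
    \fill (3,1.7) circle (3pt);
    \foreach \i in {1,...,5}{
      \draw (\i,-.4)--(\i,.7);
      \fill (\i,-.4) circle (3pt) (\i,.7) circle (3pt);
    }
  \end{scope}
\end{tikzpicture}
\end{center}
\caption{Two of the generators of $\Lambda$.}\label{fig_generators}
\end{figure}

\begin{theorem}\label{thm_three}
  For every $r\ge0$ we have $\J_r([3])=\Lambda_r$. Moreover, if $r\ge1$ and
  a weight system on $\J_r([3])$ vanishes on $t\Lambda_{r-1}$, then its
  three legs are separated.
\end{theorem}
\begin{proof}
  We use induction on $r$, the case $r=0$ being the AS relation. Let
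  $r\ge1$ and let $W$ vanish on $t\Lambda_{r-1}$.

  Consider a diagram $D$ with two legs at distance one. Removing these legs
  turns the vertex that carries them into a leg $p$, and leaves a diagram
  $E$ with two legs. Let $w$ be the vertex of $E$ carrying $p$. If $w$ lies
  on no cycle, then $p$ is attached to a bridge with no legs on one side,
  and $E=0$ by \eqref{eq_kirchhoff}. Otherwise, removing $p$ and $w$ leaves
  a connected diagram with three legs and $r-1$ loops. By induction it is
  an element $\lambda$ of $\Lambda_{r-1}$. Then $D$ is $\lambda$ inserted
  into a tree with a bubble, so $D=\pm2t\lambda$. Thus all legs are
  central for $W$.

  If the legs were not separated, then some chord would be nonzero by
  Lemma~\ref{lem_moves}. But adding a chord to
  $\lambda\in\J_{r-1}([3])=\Lambda_{r-1}$ gives $\pm t\lambda$. This proves
  the second claim.

  Now let $W$ vanish on all of $\Lambda_r$. By the second claim and
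  Theorem~\ref{thm_separated}, $W$ is antisymmetric. Its value on a diagram
  then equals its value on the antisymmetrization of that diagram, which is
  zero. Hence $W=0$, and the first claim follows.
\end{proof}

In particular, $\Lambda_1$ is spanned by $t$, because by
Lemma~\ref{lem_central} a nonzero weight system with one loop cannot have
three separated legs.

Let $F=\bigoplus_r\J_r([4])$. For distinct $i,j\in[4]$, let
$\tau_{ij}=\tau_{ji}$ be the operator on $F$ that adds an edge between the
edges of the legs $i$ and $j$. Both ends are attached as in the definition
of $G[u,e]$, with $e$ directed towards the leg. Let
$\kappa:F\to\Lambda_+$ merge the legs $3$ and $4$ into a vertex carrying a
new leg~$3$. These maps are $\Lambda$-linear. Up to signs and names of
legs, composing a weight system with $\tau_{ij}$ is a chord, and composing
it with $\kappa$ is a cut.

\begin{lemma}\label{lem_words}
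  Let $r\ge2$. Modulo $\Lambda_+^2$, the space $\Lambda_r$ is spanned by
  the elements $\kappa\,\omega\,T$, where $T\in\J_0([4])$ is a tree and
  $\omega$ is a product of $r-1$ of the operators $\tau_{ij}$.
\end{lemma}
\begin{proof}
  Let $W$ be a nonzero weight system on $\Lambda_r=\J_r([3])$ that vanishes
  on $\Lambda_r\cap\Lambda_+^2$. We show, for $\ell=0,\dots,r-1$, that
  there is a product $\omega$ of $\ell$ operators $\tau_{ij}$ such that the
  weight system
  $$
    W_\ell=W\kappa\,\omega\quad\text{on }\J_{r-1-\ell}([4])
  $$
  is not antisymmetric, and in particular is nonzero. The case $\ell=r-1$
  then proves the lemma.

  The legs of $W$ are central by Theorem~\ref{thm_three}, so the case
  $\ell=0$ is Lemma~\ref{lem_cut}. Suppose that $W_\ell$ has been found and
  that $\ell<r-1$. It vanishes on $\Lambda_+F$, since
  $\kappa(\Lambda_+F)\subseteq\Lambda_+^2$. By Theorem~\ref{thm_three},
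  \begin{equation}\label{eq_bracket}
    \begin{minipage}{.8\textwidth}
      a diagram in $F$ that has at least one loop and has two legs at
      distance one belongs to $\Lambda_+F$.
    \end{minipage}
  \end{equation}
  Indeed, it is obtained by inserting a connected diagram with three legs
  into a tree. Hence all legs of $W_\ell$ are central. They are not
  separated, by Theorem~\ref{thm_separated}. By Lemma~\ref{lem_moves}, some
  chord $W_{\ell+1}=W_\ell\tau_{ij}$ is nonzero and symmetric in two legs,
  and so it is not antisymmetric.
\end{proof}

It remains to reduce products of the $\tau_{ij}$ to ladders. The
computation is close to Vogel's calculus of words in three
letters~\cite{Kn2,Vo}, and it is short because we may ignore products.

\begin{theorem}\label{thm_vogel}
  The algebra $\Lambda$ is generated by $t$ and the elements $x_n$ with
  $n\ge3$ odd.
\end{theorem}
\begin{proof}
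  We work in $M=F/\Lambda_+F$, on which the $\tau_{ij}$ and the
  permutations of $[4]$ act. The map $\kappa$ induces a map from $M$ to
  $\Lambda_+/\Lambda_+^2$.

  Attach one end of a new edge next to the leg $i$ of a diagram, and apply
  \eqref{eq_kirchhoff} to the other end, with $U$ the set of all the
  original trivalent vertices. One of the four terms has a bubble, so on
  $M$ we get $\sum_{j\neq i}\tau_{ij}=0$. These four equations imply that
  $\tau_{1i}=\tau_{jk}$ whenever $\{i,j,k\}=\{2,3,4\}$. Next, by IHX, the
  operator $\tau_{jk}-\tau_{jk}(j\,k)$ sends each diagram to plus or minus
  a diagram as in \eqref{eq_bracket}. Writing $a_i=\tau_{1i}$ and
  $s_i=(j\,k)$, we therefore have, on $M$,
  \begin{equation}\label{eq_relations}
    a_2+a_3+a_4=0\qquad\text{and}\qquad a_is_i=a_i.
  \end{equation}

  Let $H(ab|cd)$ now denote a tree with four legs, and put
  $$
    v_i=H(1j|ik)+H(1k|ij)\qquad\text{and}\qquad w_i^{(\ell)}=a_i^\ell v_i.
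  $$
  The $v_i$ add up to zero by AS. They span $\J_0([4])$, since for instance
  $v_3-v_4=3H(12|34)$ by \eqref{eq_ihx}. Each permutation $\sigma$ of
  $\{2,3,4\}$ sends $w_i^{(\ell)}$ to $w_{\sigma(i)}^{(\ell)}$. We claim
  that
  \begin{enumerate}
  \item the three elements $w_i^{(\ell)}$ span the images of the trees
    under all products of $\ell$ of the $a_i$;
  \item they add up to zero if $\ell$ is even, and they are equal if $\ell$
    is odd.
  \end{enumerate}
  This holds for $\ell=0$. If it holds for an odd $\ell$, then
  $a_iw_j^{(\ell)}=w_i^{(\ell+1)}$ for all $i$ and $j$, and these elements
  add up to zero over $i$ by \eqref{eq_relations}. If it holds for an even
  $\ell$, then $a_is_i=a_i$ gives
  $$
    a_iw_j^{(\ell)}=a_iw_k^{(\ell)}=-\tfrac12\,w_i^{(\ell+1)}.
  $$
  Applying $a_2+a_3+a_4=0$ to $w_i^{(\ell)}$, we get
  $2w_i^{(\ell+1)}=w_j^{(\ell+1)}+w_k^{(\ell+1)}$ for each $i$, so the three
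  elements are equal. The claim follows.

  Let $r\ge2$ and $\ell=r-1$. By Lemma~\ref{lem_words}, the elements
  $\kappa w_i^{(\ell)}$ span $\Lambda_r$ modulo $\Lambda_+^2$. We have
  $\kappa s_2=-\kappa$ by AS, while $s_2$ fixes $w_2^{(\ell)}$. Hence
  $\kappa w_2^{(\ell)}=0$. If $r$ is even, then all three elements vanish.
  If $r$ is odd, then they are multiples of $\kappa w_3^{(\ell)}$. Since
  $v_3=(1+s_3)H(12|34)$, the relations \eqref{eq_relations} give
  $$
    w_3^{(\ell)}=2\,\tau_{13}^{\,\ell}\,H(12|34).
  $$
  Up to sign, $\tau_{13}^{\,\ell}H(12|34)$ is the ladder with $r$ rungs
  whose rails join $1$ to $2$ and $3$ to $4$. Thus
  $\kappa w_3^{(\ell)}=\pm2x_r$. We have shown that
  $\Lambda_+/\Lambda_+^2$ is spanned by $t,x_3,x_5,\dots$, and the theorem
  follows by induction on the degree.
\end{proof}

Kneissler~\cite[Section~1]{Kn2} proved that the subalgebra generated by $t$
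and the $x_n$ has dimension at most $\lfloor r^2/12+1/2\rfloor+1$ in degree
$r$. By Theorem~\ref{thm_vogel}, this is a bound for all of $\Lambda$.

\begin{corollary}\label{cor_closed}
  For $n\ge1$, the connected trivalent graphs with $2n$ vertices span,
  modulo AS and IHX, a space of dimension at most
  $$
    \Bigl\lfloor\frac{(n-1)^2}{12}+\frac12\Bigr\rfloor+1.
  $$
  All trivalent graphs with $2n$ vertices, connected or not, span a space
  of dimension $\exp O(n^{3/4})$.
\end{corollary}
\begin{proof}
  A graph with a self-loop vanishes by AS. In any other connected trivalent
  graph, replace a leaf of a spanning tree with three legs. The result is a
  connected diagram with $n-1$ loops. Hence the first space is a quotient
  of $\J_{n-1}([3])=\Lambda_{n-1}$, and Kneissler's bound applies.

  The second dimension is thus at most the coefficient of $z^n$ in
  $\prod_{k\ge1}(1-z^k)^{-k^2}$. At $z=e^{-\delta}$, the logarithm of this
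  product is $\sum_{j,k}k^2e^{-jk\delta}/j=O(\delta^{-3})$. The coefficient
  is therefore at most $\exp\bigl(n\delta+O(\delta^{-3})\bigr)$, and we take
  $\delta=n^{-1/4}$.
\end{proof}

The first space in Corollary~\ref{cor_closed} is the top degree part of the
cohomology of Kontsevich's odd graph complex in loop order
$n+1$~\cite{Wi}. The second is dual to the space of rational invariants of
integral homology spheres of Ohtsuki type $3n$, modulo those of lower
type~\cite{GO,Le}. The number of independent finite type invariants of
homology spheres thus grows subexponentially.

\section{Final remarks}\label{sec_final}

Our two solutions use Proposition~\ref{prop_sweep} in different ways. When
every leg is in the pool, its last step rules out antisymmetry. This gives
Theorem~\ref{thm_separated}, and it confines the analysis of $\Lambda$ to
diagrams with four legs. For knots we leave most legs outside the pool.
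Antisymmetry can then no longer be excluded, but an antisymmetrized gluing
is cheap to describe.

We have not tried to optimize the constant $19$ in
Theorem~\ref{thm_growth}. The exponent $n\log\log n$, however, is not far
from the truth. By Dasbach's theorem~\cite{Da}, there is an order
$k=O(\log^2n)$ with at least $n^2$ algebraically independent invariants.
Their monomials with $\lfloor n/k\rfloor$ factors lie in $\V_n$, and there
are at least $n^{\lfloor n/k\rfloor}$ of them. Hence, for some $c>0$ and
all large $n$,
$$
  \frac{c\,n}{\log n}\,\le\,\log\dim\V_n\,\le\,19\,n\log\log n,
$$
whereas $\log\xi_n\sim n\log n$.

We have not proved an exponential bound. The only factor in
Lemma~\ref{lem_count} that is larger than exponential comes from assigning
legs to the ancestors of their leaves. Is $\dim\V_n\le C^n$ for some
constant $C$? This would follow if, in the proof of
Proposition~\ref{prop_split}, the pool could always be kept of bounded
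size.

Theorem~\ref{thm_vogel} gives generators for $\Lambda$ but not all the
relations. Kneissler's relations are not enough, since $t$ is a zero
divisor~\cite{Vo}. What is the exact dimension of $\Lambda_r$?

Our last question returns to the Fishburn numbers. Stoimenow's matchings
span the space of chord diagrams dual to $\V_n/\V_{n-1}$, and by
Theorem~\ref{thm_growth} some $n^{o(n)}$ of them already do. Through the
bijections of~\cite{BMCDK,CC}, such a spanning set is a family of Fishburn
trees. Is there a natural description of one?

\end{document}
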